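\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[UKenglish]{babel}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{proposition}{Proposition}
\newtheorem*{question*}{Question}
\newcommand{\currentstatementname}{}
\newtheorem*{genericclaim}{\currentstatementname}
\newenvironment{restated}[1]{\renewcommand{\currentstatementname}{#1}\begin{genericclaim}}{\end{genericclaim}}
\theoremstyle{definition}
\newtheorem*{notation*}{Notation}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem*{claim*}{Claim}
\newenvironment{proofclaim}{\begin{proof}[Proof of Claim]}{\end{proof}}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
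\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\gen}[1]{\langle#1\rangle}

\title{The Sylow $2$-subgroups of simple ranked groups are algebraic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\emph{Ex ungue leonem.}

\rule{.7\textwidth}{.5pt}
\end{center}

\begin{abstract}
We prove that the Sylow $2$-subgroups of an infinite simple group of finite Morley rank are isomorphic to those of a connected reductive algebraic group. The same holds for every connected group of odd type. No assumption is made on definable sections or on the Pr\"ufer rank. The proof attaches a root datum to the group, and it also describes the conjugacy of $2$-subgroups. In particular, a connected group of finite Morley rank with no infinite elementary abelian subgroup has exactly the $2$-fusion of a complex reductive group.
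\end{abstract}

\begin{center}
\rule{.7\textwidth}{.5pt}

\medskip
\S~\ref{S:intro}. Introduction \quad --- \quad \S~\ref{S:A}. Theorem~\ref{t:sylow} \quad --- \quad \S~\ref{S:B}. Theorem~\ref{t:fusion}
\end{center}

\section{Introduction}\label{S:intro}

The Cherlin--Zilber conjecture predicts that an infinite simple group of finite Morley rank (a simple \emph{ranked} group) is algebraic. Say that a group is $U_p^\perp$ if it has no infinite elementary abelian $p$-subgroup. The conjecture is a theorem for groups which are not $U_2^\perp$ \cite{ABC}. For the others, two questions come before any identification:
\begin{itemize}
\item which groups occur as Sylow $2$-subgroups?
\item which of their subgroups are conjugate in the ambient group?
\end{itemize}
This paper answers the first question. It answers the second up to two exceptions, both of which require infinite elementary abelian subgroups of odd exponent.

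\subsection{Two theorems and a question}

\paragraph{The Sylow problem.}
A Sylow $2$-subgroup of a $U_2^\perp$ ranked group is a finite extension of $(\bZ/2^\infty\bZ)^r$, where $r$ is the Pr\"ufer $2$-rank. Suppose the group is connected. For $r=0$, Borovik, Burdges and Cherlin showed that the Sylow subgroup is trivial \cite{BBC}; they presented this as a step in the programme of determining the possible Sylow $2$-subgroups of a counterexample to the conjecture. For $r=1$ it is that of $\bC^\times$, $\SL_2(\bC)$ or $\PGL_2(\bC)$ \cite[Proposition~27]{DJ10}. Our first theorem covers every $r$.

\begin{theorem}[``The Sylow Theorem'']\label{t:sylow}
Let $G$ be a connected, $U_2^\perp$, ranked group. Then its Sylow $2$-subgroups are isomorphic to those of a connected reductive algebraic group over $\bC$.
\end{theorem}

Complex reductive groups are themselves ranked and $U_2^\perp$, so the list is exact.

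\paragraph{Root data and fusion.}
Deloro and Wiscons \cite{DW} showed that a ranked group with a suitable \textsc{ti}-subgroup shares much of its involution structure with $\PGL_2$. They stressed that the thing to be recognised in such a configuration is a root system. We show that every connected $U_2^\perp$ ranked group has a root datum, whether or not it interprets a field.

Let $T$ be a maximal $2$-torus of $G$ and $W=N_G(T)/C_G(T)$ its \emph{Weyl group}. An element $s\in W$ is a \emph{reflection} if $[T,s]$ has Pr\"ufer rank $1$. Let $W_0$ be the subgroup generated by the reflections. We write $G_{24}\simeq\{\pm1\}\times\GL_3(\bF_2)$ for the Shephard--Todd reflection group of that name.

\begin{theorem}[``The Fusion Theorem'']\label{t:fusion}
Let $G$ be a connected, $U_2^\perp$, ranked group with Sylow $2$-subgroup $S$.
\begin{enumerate}[(i)]
\item $W_0$ has odd index in $W$. It is the direct product of a crystallographic Coxeter group and $e\geq0$ copies of $G_{24}$.
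\item Suppose $e=0$. Then there are a connected reductive group $\bG$ over $\bC$ with Weyl group $W_0$, and an isomorphism $\varphi$ from $S$ onto a Sylow $2$-subgroup of $\bG$, with the following property. For every finite $2$-group $P$, the group $W/W_0$ acts on $\Hom(P,\bG)/\bG$, naturally in $P$, and two homomorphisms $f,f'\colon P\to S$ are $G$-conjugate if and only if the classes of $\varphi f$ and $\varphi f'$ lie in one orbit.
\item If a prime $p$ divides $[W:W_0]$, then $G$ is not $U_p^\perp$. If $e>0$, then $G$ is neither $U_3^\perp$ nor $U_7^\perp$.
\end{enumerate}
\end{theorem}

\paragraph{Earlier work.}
Reflection groups appear in the generic identification theorems of Berkman and Borovik \cite{BB04,BB26} and in Burdges's work \cite{Bur}. There the reflections come from algebraic subgroups, which are supplied by a hypothesis on definable sections. The $L^*$-theory of Burdges and Cherlin \cite{BC22} weakens that hypothesis but still needs one. The closest unconditional result is also theirs: if the Weyl group of a maximal decent torus in a connected group is non-trivial of odd order, with least prime divisor $p$, then the group is not $U_p^\perp$ \cite[\S~5]{BC}.

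Several ideas are borrowed from other subjects. Recovering a torus normaliser from a root datum goes back to Tits \cite{Tits}. Dwyer and Wilkerson \cite{DwW} did this for $2$-compact groups, and our elements $h_s$ are their markings. Keeping track of root subgroups, and inducting on centralisers, follows Andersen and Grodal \cite{AG}. Our Cayley moves imitate the Cayley transforms of real reductive groups, and they are related to Aschbacher's treatment of quaternion subgroups in fusion systems \cite{Asc}. From this literature we import only one theorem, the classification of $2$-adic root data.

\paragraph{Final remarks.}
The theorems do not identify $G$ itself, and $\bG$ need not be known to be simple when $G$ is. Nor do we exclude the two exceptions in Theorem~\ref{t:fusion}. The configuration CiBo$_3$ of \cite{DJ16} would have $W_0=1$ and $|W|=3$. The group $G_{24}$ is the Weyl group of the exotic $2$-compact group, which is associated with the Benson--Solomon fusion systems \cite{LO}. Neither exception affects Theorem~\ref{t:sylow}.

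\begin{question*}
Does one have $W=W_0$ and $e=0$ in every connected, $U_2^\perp$, ranked group?
\end{question*}

\subsection{Corollaries}

\setcounter{theorem}{1}\setcounter{corollary}{0}
\begin{corollary}\label{c:simple}
The Sylow $2$-subgroups of an infinite simple ranked group are isomorphic to those of a connected reductive group over an algebraically closed field.
\end{corollary}

In the next three statements, $G$ is a connected ranked group with no infinite elementary abelian subgroup. This is the abstract form of characteristic $0$.

\setcounter{theorem}{2}\setcounter{corollary}{0}
\begin{corollary}\label{c:fusion}
There is an isomorphism $\varphi$ from a Sylow $2$-subgroup $S$ of $G$ onto one of a connected reductive group $\bG$ over $\bC$, such that two finite tuples from $S$ are $G$-conjugate if and only if their images are $\bG$-conjugate.
\end{corollary}

For such groups the following sharpens Deloro's version of Steinberg's torsion theorem \cite{Del} at the prime $2$.

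\begin{corollary}\label{c:steinberg}
For $t\in S$, the centralisers $C_G(t)$ and $C_\bG(\varphi(t))$ have isomorphic component groups.
\end{corollary}

\begin{corollary}\label{c:oneclass}
If all involutions of $G$ are conjugate, for instance if $G$ has a definable strongly embedded subgroup, then its Pr\"ufer $2$-rank is at most $2$.
\end{corollary}

\subsection{A guide to the prerequisites}\label{s:guide}

The general reference is \cite{BN}. A \emph{$p$-torus} is a divisible abelian $p$-group. A \emph{Sylow $p$-subgroup} is a maximal soluble $p$-subgroup; in a ranked group all $2$-subgroups are soluble and locally finite. Let $G$ be a $U_p^\perp$ ranked group. We use the following facts, with $p=2$ until \S~\ref{s:odd}.

\begin{enumerate}[(F1)]
\item A $p$-torus has finite Pr\"ufer rank, and its centraliser has finite index in its normaliser \cite[Theorem~6.16]{BN}. Maximal divisible abelian torsion subgroups are conjugate \cite{Che}, hence so are maximal $p$-tori.
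\item Sylow $p$-subgroups are conjugate, and are finite extensions of maximal $p$-tori (\cite[\S~6.4 and Theorem~10.11]{BN}, \cite[Theorem~4]{BC}).
\item If $G$ is connected, then every $p$-element lies in a $p$-torus \cite[Theorem~3]{BC}, and the centraliser of every $p$-torus is connected \cite[Theorem~1]{AB}.
\item In a definable quotient, $p$-elements lift to $p$-elements \cite[Exercise~11, p.~93]{BN}, and the image of a Sylow $2$-subgroup is a Sylow $2$-subgroup \cite{PW}. A quotient by a definable central subgroup is $U_p^\perp$, and maximal $p$-tori map onto its maximal $p$-tori (\cite[\S~6.1]{BN}, \cite[\S~1]{BC}).
\end{enumerate}

Four consequences will be used freely. For a connected group, ``Weyl group'' refers to a maximal $p$-torus $\Theta$.

\begin{enumerate}[(a)]
\item Let $G$ be connected. By (F3), $\Theta$ contains all $p$-elements of $C_G(\Theta)$. A $p$-element $x$ lies in every maximal $p$-torus of $C_G^\circ(x)$, and these are maximal in $G$. By the Frattini argument, conjugate elements of $\Theta$ are conjugate under the Weyl group.
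\item A soluble $p$-subgroup $P$ which normalises a definable subgroup $H$ normalises a maximal $p$-torus of $H$. Indeed, a Sylow subgroup of $N_G(H)$ containing $P$ meets $H$ in a Sylow subgroup.
\item An automorphism of finite order of $\Theta$ which is trivial on a subgroup and on the quotient is trivial, because $\Hom(\Theta,\Theta)$ is torsion-free. Hence factoring a connected group by a definable central subgroup changes neither the Weyl group nor the ranks of the tori $[\Theta,w]$. If $Z(G)$ is finite then $G/Z(G)$ is centreless \cite[Lemma~6.1]{BN}. So in an induction on $\rk G$ about these data, $G$ may be assumed centreless.
\item Suppose an element $m$ of a definable subgroup $M$ normalises a subgroup $U$ and induces on it an automorphism of $2$-power order. Then a $2$-element of $M$ induces the same automorphism: lift torsion modulo $C_M(U)$.
\end{enumerate}

A \emph{$\bZ_2$-root datum} consists of a free $\bZ_2$-module $\Lambda$ of finite rank, a finite subgroup of $\GL(\Lambda)$ generated by reflections, and an equivariant choice, for each reflection $s$, of a rank one submodule $\bZ_2\alpha_s^\vee\leq\Lambda$ containing $(1-s)\Lambda$.

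\begin{enumerate}[(F1),start=5]
\item Every $\bZ_2$-root datum is the product of one obtained from a connected complex reductive group by extending scalars, and of copies of one exotic datum (\cite{DwW}, \cite[\S~8]{AG}). The exotic datum has rank $3$ and group $G_{24}$. Its reduction modulo $2$ is the natural module for $\GL_3(\bF_2)$, and its reflections are the elements $-x$ with $x$ an involution of the simple factor.
\end{enumerate}

\section{Theorem~\ref{t:sylow}}\label{S:A}

\begin{restated}{Theorem~\ref{t:sylow}}
Let $G$ be a connected, $U_2^\perp$, ranked group. Then its Sylow $2$-subgroups are isomorphic to those of a connected reductive algebraic group over $\bC$.
\end{restated}

The proof has three stages.
\begin{itemize}
\item The reflections generate a subgroup of odd index (\S~\ref{s:reflections}). Each has a root and a distinguished set of lifts (\S~\ref{s:roots}).
\item The lifts of commuting reflections are studied in \S~\ref{s:commuting}. This is the technical part, and it also serves for Theorem~\ref{t:fusion}.
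\item The lifts satisfy Tits's relations in a suitable model of the normaliser (\S~\ref{s:normaliser}).
\end{itemize}

\begin{notation*}
Until \S~\ref{s:odd}, $G$ is connected, $U_2^\perp$ and ranked, and ``torus'' means $2$-torus. Fix a maximal torus $T$, of rank $r$. Put $C=C_G(T)$, $N=N_G(T)$ and $W=N/C$. Let $\mu$ be the group of complex roots of unity of $2$-power order, and $\Lambda=\Hom(\mu,T)\simeq\bZ_2^r$.

For $w\in W$, let $T_w=[T,w]$ and let $T_w^+$ be the largest subtorus centralised by $w$. Then $T=T_w^+T_w$.

For $A\leq T$, the group $G_A=C_G^\circ(A)$ contains $C$ by (F3). Let $W_A=(G_A\cap N)/C$ be its Weyl group. If $A$ is a torus, then $W_A$ is the pointwise stabiliser of $A$.
\end{notation*}

\subsection{Reflections}\label{s:reflections}

\begin{proposition}\label{p:odd}
$W_0$ has odd index in $W$.
\end{proposition}

\begin{proof}
Let $G$ be a counterexample of least rank. By (c) we may take it centreless. For $1\neq A\leq T$ the group $G_A$ is proper, so all $2$-elements of $W_A$ lie in $W_0$. In particular, a $2$-element $w$ with $T_w^+\neq1$ lies in $W_0$.

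Let $w$ be a $2$-element with $T_w^+=1$. Its characteristic polynomial on $\Lambda$ is a product of polynomials $X^{2^k}+1$, since these are irreducible over $\bQ_2$. Hence $\det w=(-1)^r$. So every $2$-element outside $W_0$ has determinant $(-1)^r$. If $W_0\neq1$, such an element $w$ lies in a Sylow $2$-subgroup of $W$ together with some reflection $s$. But $w$ and $ws$ have opposite determinants. Therefore $W_0=1$.

It follows that $-1$ is the only involution of $W$, and that $r\geq2$. Lift $-1$ to a $2$-element $n\in N$. The subgroup $E=\{t\in T:t^2=1\}$ centralises $n$. So it normalises a maximal torus $T'$ of $C_G^\circ(n)$, and $n\in T'$. The Weyl group of $T'$ has only one involution and $|E|\geq4$. Hence some involution $z\in E$ centralises $T'$. Then $n\in T'\leq G_{\gen z}$, although $W_{\gen z}$ has odd order. This is a contradiction.
\end{proof}

We record some linear algebra. The only roots of unity in $\bQ_2$ are $\pm1$. By (c), a reflection $s$ is therefore an involution, it inverts $T_s$, and it is determined by $T_s$. It is also the only non-trivial element of $W$ centralising $T_s^+$. If distinct reflections $s,t$ commute, then $T_t\leq T_s^+$.

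Let $s\neq t$ be reflections and let $m$ be the order of $st$. Choose generators $v_s,v_t$ of $\Hom(\mu,T_s)$ and $\Hom(\mu,T_t)$, and write $s(v_t)=v_t+xv_s$ and $t(v_s)=v_s+yv_t$. On the plane they span, $st$ has order $m$, determinant $1$ and trace $xy-2\in\bQ_2$. Hence
\begin{equation}\label{e:cartan}
(m,xy)\in\{(2,0),(3,1),(4,2),(6,3)\}.
\end{equation}
If $m\geq3$, one of $x,y$ is odd, say $x$. Then modulo $2$ the reflection $s$ fixes $v_s$ and moves $v_t$. So $T_s$ and $T_t$ have different involutions, and
\begin{equation}\label{e:disjoint}
T_s\cap T_t=1\quad\text{when $s$ and $t$ do not commute.}
\end{equation}

\subsection{Roots}\label{s:roots}

A \emph{frame} is a $2$-subgroup $\Sigma$ of $G$ containing $T$. It lies in $N$ and meets $C$ in $T$; we say that it lies \emph{over} its image in $W$. The frames over a $2$-subgroup $B\leq W$ are the Sylow $2$-subgroups of the preimage of $B$. So they exist and are conjugate under $C$. Frames over Sylow $2$-subgroups of $W$ are Sylow $2$-subgroups of $G$.

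For a reflection $s$, let $Q_s$ be the set of $2$-elements of $N$ which lie over $s$ and are conjugate in $C_G(T_s^+)$ to an element of $T_s$. The group $N$ permutes these sets.

\begin{proposition}\label{p:roots}
Let $s$ be a reflection.
\begin{enumerate}[(i)]
\item If the image of a frame $\Sigma$ contains $s$, then $Q_s\cap\Sigma$ is a single coset of $T_s$. All elements of $Q_s$ have the same square $h_s\in T_s$, and $h_s^2=1$.
\item There are surjections $\alpha_s^\vee\colon\mu\to T_s$ and $\alpha_s\colon T\to\mu$ with
\[t^s=t\cdot\alpha_s^\vee(\alpha_s(t))^{-1},\qquad\alpha_s(\alpha_s^\vee(\lambda))=\lambda^2,\qquad\alpha_s^\vee(-1)=h_s.\]
Moreover $\ker\alpha_s=T_s^+\gen{h_s}$, and this group meets $T_s$ in $\gen{h_s}$.
\item The group $L_s=C_G(\ker\alpha_s)$ is connected. Every element of $Q_s$ is conjugate in $L_s$ to $\tau_s=\alpha_s^\vee(\sqrt{-1})$.
\item For $A\leq T$, one has $s\in W_A$ if and only if $A\leq\ker\alpha_s$.
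\end{enumerate}
\end{proposition}

\begin{proof}
Let $L=C_G(T_s^+)$. It is connected, with Weyl group $\gen s$.

(i) An element of $\Sigma$ over $s$ is $L$-conjugate into $T=T_s^+T_s$. Multiplying it by an element of the central torus $T_s^+$, we obtain $a\in Q_s\cap\Sigma$. Say $a^g=\tau\in T_s$ with $g\in L$. The $T$-conjugates of $a$ form the coset $aT_s$. Any other element of $Q_s\cap\Sigma$ is $T$-conjugate to some $au$ with $u\in T_s^+$. Then $\tau u$ is $L$-conjugate into $T_s$, so $u\in T_s$ by (a).

The element $a^2\in T$ is $L$-conjugate to $\tau^2$, so it lies in $T_s$. It is fixed by $s$, so it has order at most $2$. Since $Q_s$ is a single $C$-class, $h_s=a^2$ does not depend on $a$.

(ii) If $h_s\neq1$, let $\alpha_s^\vee$ be any isomorphism and define $\alpha_s$ by the first formula. Its kernel is $C_T(s)=T_s^+\gen{h_s}$. If $h_s=1$, then $\tau$ is the involution of $T_s$. It is conjugate to $a$, hence not central in $L$, so $T=T_s^+\times T_s$. Let $\alpha_s^\vee$ have kernel $\{\pm1\}$, and put $\alpha_s(u\,\alpha_s^\vee(\lambda))=\lambda^2$ for $u\in T_s^+$.

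(iii) We have $\tau=\tau_s^{\pm1}$, and $a$ inverts $\tau_s$, so we may assume $\tau=\tau_s$. Then $g$ centralises $a^2=\tau_s^2=h_s$. Hence $g\in L_s$ and $a\in T^{g^{-1}}\leq L_s^\circ$. By the Frattini argument, $L_s=L_s^\circ C\gen a=L_s^\circ$.

(iv) If $A\leq\ker\alpha_s$, then $L_s\leq G_A$. Conversely let $s\in W_A$, so that $A\leq C_T(s)$. This suffices when $h_s\neq1$. Suppose $h_s=1$. By (i) applied to $G_A$, an element over $s$ is conjugate to $\tau_s$ in $C_{G_A}(T_s^+)$. So $\tau_s$ is not in the central subgroup $AT_s^+$. As $C_T(s)=T_s^+\times\gen{\tau_s}$, we get $A\leq T_s^+$.
\end{proof}

Thus $(\Lambda,W_0,\{\bZ_2\alpha_s^\vee\})$ is a $\bZ_2$-root datum, invariant under $W$. We call it \emph{the root datum of $G$}. Theorem~\ref{t:fusion}(i) now follows from Proposition~\ref{p:odd} and (F5).

For a complex reductive group this is the usual root datum, tensored with $\bZ_2$. Indeed $T$ is Zariski dense in a maximal algebraic torus, and the standard lift of a reflection is conjugate to $\alpha^\vee(\sqrt{-1})$ under the corresponding image of $\SL_2(\bC)$.

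\subsection{Commuting reflections}\label{s:commuting}

Let $s\neq t$ be commuting reflections, with lifts $a\in Q_s$ and $b\in Q_t$ in one frame. Then $b$ normalises the coset $aT_s$, and $a$ normalises $bT_t$. So
\begin{equation}\label{e:comm}
[a,b]\in T_s\cap T_t\leq\gen{h_s}\cap\gen{h_t}.
\end{equation}

Call a set of reflections \emph{closed} if it is the set of all reflections in some $W_A$. By Proposition~\ref{p:roots}(iv), this depends only on the root datum. Singletons are closed. So is any subset $R'$ of a closed set $R$ of commuting reflections: enlarge $A$ by the tori $T_t$ for $t\in R\setminus R'$.

\begin{notation*}
A \emph{Cayley datum} consists of a closed set $R$ of pairwise commuting reflections, a frame $\Sigma$ whose image contains and normalises $R$, and elements $a_s\in Q_s\cap\Sigma$ for $s\in R$. Given one, put
\[Z=\bigcap_{s\in R}\ker\alpha_s,\qquad Y_s=\gen{\tau_s,a_s},\qquad Y=Z\prod_{s\in R}Y_s,\qquad Y_{\hat s}=Z\prod_{t\neq s}Y_t.\]
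The reflections of $W_Z$ are those in $R$. The group $Y_s$ is quaternion of order $8$ if $h_s\neq1$, and a four-group otherwise. Let $V_s=Y_s/\gen{h_s}$. By \eqref{e:comm}, each $Y_s$ is normal in $Y$, and $V=Y/Z$ is the direct product of the four-groups $V_s$.

Let $U$ be the group of elements of $\Sigma$ which permute the cosets $a_sZ$. It contains $Y$ and permutes the $Y_s$. Let $U_s$ be the stabiliser of $s$ in $U$; it acts trivially on $V_s$.

Let $M$ be the group of elements of $G_Z$ which normalise each $Y_s$ and induce on each $V_s$ an automorphism of order $1$ or $3$. It is definable and $U$-invariant, and $Y\trianglelefteq M$.
\end{notation*}

For $t\in T$ and $s\in R$, we have $[t,s]\in Z$ if and only if $\alpha_s(t)=\pm1$. Hence
\begin{equation}\label{e:A}
U\cap T=\{t\in T:[t,s]\in Z\text{ for all }s\in R\}=Z\gen{\tau_s:s\in R}=Y\cap T.
\end{equation}
In particular $U/Z$ is finite. An automorphism of $U$ which is trivial on $Z$ and on $U/Z$ is given by a cocycle of a finite $2$-group with values in $Z$, so it has $2$-power order. The same holds for $U_s$.

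\begin{proposition}\label{p:M}
Fix a Cayley datum.
\begin{enumerate}[(i)]
\item $Y$ contains all $2$-elements of $M$.
\item If $m\in M$ normalises $U_s$ and is trivial on $V_s$, then it is trivial on $U_s/Y_{\hat s}$.
\item Suppose the action of $m\in M$ on $V$ commutes with that of $U$. Then some $g\in M$ with the same action on $V$ normalises $U$ and satisfies $[U,g]\leq Y$ and $[U,g^3]=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $A=Y\cap T$. No root vanishes on $A$, so $W_A$ has odd order by Proposition~\ref{p:odd}. Hence $Y\cap G_A=A$.

Let $X\geq Y$ be a Sylow $2$-subgroup of $M$. It acts trivially on $V$, so it normalises $A$, and hence a maximal torus $T^h$ with $h\in G_A$. Now $Y\cap T^h=A$, so $Y/A$ embeds in the Weyl group of $T^h$ in $G_Z$. It has order $2^{|R|}$. By Proposition~\ref{p:odd} its image is the unique Sylow $2$-subgroup $\gen R^h$. Therefore $X=Y(X\cap T^h)$.

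If $t\in T$ and $t^h\in X$, then $[t^h,Y]\leq Z$. So $[t,s]\in Z$ for all $s\in R$. By \eqref{e:A} we get $t\in A$ and $t^h=t$. Thus $X=Y$.

(ii) We have $[U_s,m]\leq U_s\cap M=Y$. So $m$ is trivial on the central subgroup $V_s$ of $U_s/Y_{\hat s}$ and on the quotient by it. Hence it acts on $U_s/Y_{\hat s}$ with order at most $2$. Replacing $m$ by an odd power, we may assume that it acts on $U_s$ with $2$-power order. By (d) and (i), it then acts as an element of $Y$. But $Y$ centralises $U_s/Y_{\hat s}$.

(iii) Let $M_0=C_M(V)$. By (i), $U$ is a Sylow $2$-subgroup of the definable group $M_0U$, which $m$ normalises. So some $g\in mM_0$ normalises $U$, and $[U,g]\leq U\cap M=Y$. Then $g^3$ is trivial on $Z$, $Y/Z$ and $U/Y$, so it acts on $U$ with $2$-power order. Replace $g$ by $g^{4^j}$ for large $j$.
\end{proof}

The next proposition finds the part of a frame which, in an algebraic group, would centralise the root subgroups of $s$.

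\begin{proposition}[Rank one]\label{p:one}
Let $\Sigma$ be a frame whose image contains and centralises the reflection $s$. Let $D_s$ be the subgroup $T_s\cup(Q_s\cap\Sigma)$. Then $\Sigma$ has a normal subgroup $K_s=K_s(\Sigma)$ with the following properties.
\begin{enumerate}[(i)]
\item $\Sigma=D_sK_s$, $[D_s,K_s]=1$, $D_s\cap K_s=\gen{h_s}$ and $K_s\cap T=\ker\alpha_s$.
\item For each $a\in Q_s\cap\Sigma$, some element of $C_{L_s}(K_s)$ normalises $\gen{\tau_s,a}$ and acts with order $3$ on $\gen{\tau_s,a}/\gen{h_s}$. In particular $a$, $\tau_s$ and $\tau_s^{-1}$ are conjugate in $C_{L_s}(K_s)$.
\item The construction commutes with conjugation by $N$, and $K_s(\Sigma')=K_s(\Sigma)\cap\Sigma'$ for such frames $\Sigma'\leq\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Use the Cayley datum $(\{s\},\Sigma,a)$, so that $G_Z=L_s$. Let $\rho\in T_s$ be a square root of $\tau_s$. It fixes $\tau_s$ and conjugates $a$ to $a\tau_s$.

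The group $Y_s$ normalises $C_{L_s}^\circ(a)$, and hence one of its maximal tori. By Proposition~\ref{p:roots}(iii) and (F1), this torus is $T^x$ for some $x\in L_s$ with $\tau_s^x=a$. If $\tau_s$ centralised $T^x$, then $a$ would lie in $G_{Z\gen{\tau_s}}$, whose Weyl group has odd order. So $\tau_s$ acts on $T^x$ as $s^x$, and inverts $\rho^x$. Then $\rho^x$ fixes $a$ and conjugates $\tau_s$ to $\tau_sa$. Thus $\rho$ and $\rho^x$ normalise $Y_s$ and induce $\GL_2(\bF_2)$ on $V_s$. In particular $M$ acts non-trivially on $V_s$.

Take $g$ as in Proposition~\ref{p:M}(iii), non-trivial on $V_s$, and put $K_s=C_U(g)$. By coprime action, $U=Y_sK_s$ and $K_s\cap Y=Z$. By Proposition~\ref{p:M}(ii), the subgroup $K_s/Z=C_{U/Z}(g)$ does not depend on the choice of $g$.

An element of $K_s$ induces on $Y_s$ an inner automorphism commuting with $g$. So it centralises $Y_s$. It acts on $T_s$ by $\pm1$, so it centralises $T_s$ as soon as it fixes an element of order $4$ there. If $h_s\neq1$, it fixes $\tau_s$. If $h_s=1$, note that $\rho$ normalises $M$ and $U=C_\Sigma(Y/Z)$, hence also $K_s$. So $[\rho,K_s]\leq K_s\cap T_s=1$, by \eqref{e:A}. In both cases $[D_s,K_s]=1$.

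Since $T_s$ is transitive on $Q_s\cap\Sigma$, we have $\Sigma=T_sU$, and $K_s$ does not depend on $a$. This proves (i), (ii) and invariance under conjugation. Finally $g$ normalises $U\cap\Sigma'$, which gives the rest of (iii).
\end{proof}

By (iii), the statement ``$x\in K_s$'' does not depend on the size of the frame in which we work.

\begin{proposition}[Rank two]\label{p:two}
Let $s\neq t$ be commuting reflections, and let $a\in Q_s$ and $b\in Q_t$ lie in a frame over $\gen{s,t}$. In $\gen{L_s,L_t}$, the element $ab$ is conjugate to $\tau_s\tau_t$ if $b\in K_s$, and to $\tau_t$ otherwise. If $\{s,t\}$ is closed, then $b\in K_s$; in particular $ab=ba$.
\end{proposition}

\begin{proof}
As $b$ centralises $T_s$, we can write $b=dk$ with $d\in T_s$ and $k\in K_s$. By \eqref{e:comm}, $d^2=[a,b]\in\gen{h_s}$. So we may take $d=1$ or $d=\tau_s$.

If $d=1$, then $ab$ is $L_s$-conjugate to $\tau_sb$. This is $L_t$-conjugate to $\tau_s\tau_t$, because $\tau_s\in\ker\alpha_t$. If $d=\tau_s$, then $ab=(a\tau_s)k$ is $L_s$-conjugate to $\tau_sk=b$, which is $L_t$-conjugate to $\tau_t$.

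Now suppose that $s$ and $t$ are the only reflections of $W_A$. By Proposition~\ref{p:odd}, $W_A$ centralises both. So every $G_A$-conjugate of $\tau_t$ in $T$ lies in $T_t\leq\ker\alpha_s$. Exchanging the roles of $s$ and $t$ above shows that $ab$ is $G_A$-conjugate to $\tau_s\tau_t$ or to $\tau_s$. Neither lies in $\ker\alpha_s$. So $ab$ is not $G_A$-conjugate to $\tau_t$, and $b\in K_s$.
\end{proof}

\subsection{The normaliser}\label{s:normaliser}

We know little about $C$, so we replace $N$ by an extension of $W$ by $T$ with the same $2$-subgroups. This is a variant of the model theorem for constrained fusion systems \cite{BCGLO}.

\begin{proposition}\label{p:model}
There is an extension $\cN$ of $W$ by $T$ with the following property. Each frame $\Sigma$, over $B$ say, has an isomorphism $\varphi_\Sigma$ onto the preimage $\cN_B$ of $B$, inducing the identity on $T$ and on $B$. If $n\in N$ conjugates a frame $\Sigma$ into a frame $\Sigma'$, then $\varphi_\Sigma$ and $\varphi_{\Sigma'}$ carry this map to conjugation by an element of $\cN$ with the same image in $W$.
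\end{proposition}

\begin{proof}
Let $B_0$ be a Sylow $2$-subgroup of $W$. A frame over $B_0$ defines a class in $H^2(B_0,T)$. It is stable, because frames over $B_0\cap B_0^w$ are $C$-conjugate. So it is the restriction of a class in $H^2(W,T)$ \cite[Theorem~XII.10.1]{CE}. Let $\cN$ be the corresponding extension.

For a $2$-subgroup $B\leq W$, consider the pairs formed by a frame over $B$ and an isomorphism of extensions from it to $\cN_B$. Let $\cI(B)$ be the set of such pairs modulo conjugation by $C$. An element of $C$ normalising a frame acts on it through $Z^1(B,T)$, hence as an element of $T$ by (d). So $\cI(B)$ is a torsor under $H^1(B,T)$. These torsors have restriction maps, they are permuted by $W$, and $B$ acts trivially on $\cI(B)$. We need a $W$-invariant family of elements compatible with restriction.

Let $X=W/B_0$, and write $B_x$ for the stabiliser of $x\in X$. Translating an element of $\cI(B_0)$ gives an invariant family $\iota_x\in\cI(B_x)$. The differences $\iota_x-\iota_y$ lie in $H^1(B_x\cap B_y,T)$. By Shapiro's lemma they form a cocycle in the middle term of
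\[H^1(W,T^X)\longrightarrow H^1(W,T^{X^2})\longrightarrow H^1(W,T^{X^3}),\]
where the maps are the usual alternating sums. Since $|X|$ is odd, averaging over one variable is a $W$-equivariant contracting homotopy for $T^X\to T^{X^2}\to T^{X^3}$. So the sequence is exact. We may therefore correct the $\iota_x$, invariantly, so that they agree on intersections. For any $B$, now restrict $\iota_x$ for an $x$ fixed by $B$.
\end{proof}

We transport the sets $Q_s$ and the groups $K_s$ to $\cN$. In $\cN$, each $Q_s$ is a single coset of $T_s$, and conjugation permutes these cosets. For a finite $2$-group $P$, the maps $\varphi_\Sigma$ induce a bijection
\begin{equation}\label{e:rep}
\Hom(P,N)/N\simeq\Hom(P,\cN)/\cN.
\end{equation}
Let $\cN_0$ be the preimage of $W_0$. It contains all $2$-elements of $\cN$.

\begin{proposition}\label{p:tits}
Suppose $G$ has the same root datum as a connected complex reductive group $\bG$. Then $\cN_0$ is isomorphic to the model $\cN(\bG)$, by an isomorphism of extensions which preserves every $Q_s$.
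\end{proposition}

\begin{proof}
Choose simple reflections for the Coxeter group $W_0$, and a lift $a_s\in Q_s\subseteq\cN_0$ of each. Then $a_s^2=h_s$, and $a_s$ acts on $T$ as $s$. We check the braid relations.

Let $s\neq t$ be simple, with lifts $a,b$, and let $st$ have order $m$. Suppose $m=2$. Then $s$ and $t$ are the only reflections centralising the largest subtorus fixed by both. So $\{s,t\}$ is closed, and $ab=ba$ by Proposition~\ref{p:two}.

Suppose $m\geq3$. Let $u=(aba\cdots)(bab\cdots)^{-1}\in T$, where each word has $m$ letters. Write the two words as $ax$ and $xc$, with $c\in\{a,b\}$. Then $xcx^{-1}$ lies over $s$, so it belongs to $Q_s$. Hence $u=a(xcx^{-1})^{-1}\in T_s$. Symmetrically $u\in T_t$, so $u=1$ by \eqref{e:disjoint}.

These relations, with those of $T$, present $\cN_0$. Indeed, the group they define maps onto $\cN_0$, and the image of $T$ is normal in it with quotient $W_0$. The same presentation holds for $\cN(\bG)$. The resulting isomorphism preserves $Q_s$ for simple $s$, hence for all $s$ by conjugation.
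\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sylow}]
Suppose first that the root datum has no exotic factor. By (F5), Proposition~\ref{p:tits} applies. By Proposition~\ref{p:odd}, a Sylow $2$-subgroup $B$ of $W_0$ is one of $W$. So the Sylow $2$-subgroups of both $G$ and $\bG$ are isomorphic to $\cN_B$.

In general, choose an involution in the torus of each exotic factor, and let $A$ be the group they generate. Every root of the non-exotic factor vanishes on $A$. A reflection $s$ of an exotic factor is non-trivial modulo $2$, so $h_s\neq1$ and $\ker\alpha_s=C_T(s)$. The reflections of $G_{24}$ which fix the chosen involution are the elements $-x$, for $x$ an involution of the point stabiliser $\mathrm{Sym}(4)\leq\GL_3(\bF_2)$. They generate $\{\pm1\}\times\mathrm{Sym}(4)$, which has index $7$.

By Proposition~\ref{p:roots}(iv), $W_A$ has odd index in $W$, and the root datum of $G_A$ has no exotic factor. So $G_A$ contains a Sylow $2$-subgroup of $G$, and the first case applies to $G_A$.
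\end{proof}

\subsection{The corollary of Theorem~\ref{t:sylow}}

\begin{proof}[Proof of Corollary~\ref{c:simple}]
The group is connected. If it is $U_2^\perp$, apply Theorem~\ref{t:sylow}. Otherwise it is a simple algebraic group over an algebraically closed field of characteristic $2$, by the main theorem of \cite{ABC}.
\end{proof}

\section{Theorem~\ref{t:fusion}}\label{S:B}

Part (i) was proved in \S~\ref{s:roots}. For part (ii), we show that all fusion comes from $N$ and from certain automorphisms of order $3$ (\S~\ref{s:cayley}), and that these automorphisms can be read off the root datum (\S~\ref{s:comparison}). Part (iii) uses torsion of odd order (\S~\ref{s:odd}).

\subsection{Cayley moves}\label{s:cayley}

\begin{definition*}
Fix a Cayley datum. For $s\in R$, take $K_s$ in the stabiliser of $s$ in $\Sigma$. A \emph{Cayley automorphism} is an automorphism $\gamma$ of $U$ such that:
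\begin{itemize}
\item $\gamma^3=1$, and $\gamma$ is trivial on $Z$ and on $U/Y$;
\item for each $s\in R$, it normalises $Y_s$ and $K_s\cap U$, and maps $\gen{a_s}$ to $\gen{\tau_s}$.
\end{itemize}
\end{definition*}

This definition makes sense in $\cN$, with no reference to $G$.

\begin{proposition}\label{p:cayley}
Cayley automorphisms exist, and each is induced by an element of $G_Z$.
\end{proposition}

\begin{proof}
By Propositions~\ref{p:one} and~\ref{p:two}, we have $Y_{\hat s}\leq K_s$ and
\[U_s/Y_{\hat s}=V_s\times(K_s\cap U)/Y_{\hat s}.\]
Proposition~\ref{p:one}(ii) gives $g_s\in L_s\leq G_Z$ which centralises $K_s$ and acts with order $3$ on $V_s$. Inverting it if necessary, we may assume that it maps $\gen{a_s}$ to $\gen{\tau_s}$. It lies in $M$ and normalises $U_s$.

The action of $\prod_sg_s$ on $V$ commutes with that of $U$. Let $g$ be given by Proposition~\ref{p:M}(iii). By Proposition~\ref{p:M}(ii), $g$ and $g_s$ agree on $U_s/Y_{\hat s}$, so $g$ normalises $K_s\cap U$. Thus $g$ induces a Cayley automorphism.

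It remains to show that any two Cayley automorphisms $\gamma,\gamma'$ are conjugate under $Y$. Let $F$ and $F'$ be their groups of fixed points. By coprime action, $F/Z$ and $F'/Z$ are complements to $V$ in $U/Z$. So they differ by a cocycle $U/Y\to V$. Both automorphisms act without non-trivial fixed points on $U_s/(K_s\cap U)\simeq V_s$. Hence $F\cap U_s$ and $F'\cap U_s$ lie in $K_s$, and the cocycle has trivial $V_s$-component on $U_s/Y$.

The module $V$ is a sum of modules induced from the $V_s$, one for each orbit of $U$ on $R$. By Shapiro's lemma the cocycle is a coboundary. After conjugating by $Y$, we may assume $F=F'$.

If $Y_s$ is a four-group, then $\gamma$ and $\gamma'$ agree on it; put $v_s=1$. If $Y_s$ is quaternion, there is a unique $v_s\in V_s=\operatorname{Inn}(Y_s)$ which conjugates the restriction of $\gamma$ to that of $\gamma'$. The action of $F$ on $Y$ commutes with $\gamma$ and $\gamma'$. By uniqueness, $F$ fixes $v=(v_s)\in V$. So a lift $y\in Y$ of $v$ normalises $F$. Then $\gamma^y$ and $\gamma'$ agree on $Y$ and on $F$, hence on $U$.
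\end{proof}

Let $P$ be a finite $2$-group. A \emph{Cayley move} replaces a homomorphism $f\colon P\to U\leq N$ by $\gamma f$, for some Cayley datum and some Cayley automorphism $\gamma$. Two homomorphisms $P\to N$ are \emph{linked} if they are related by the equivalence relation generated by $N$-conjugacy and Cayley moves.

\begin{proposition}\label{p:generation}
Two homomorphisms $P\to N$ are $G$-conjugate if and only if they are linked.
\end{proposition}

\begin{proof}
One direction is Proposition~\ref{p:cayley}. For the other, let $P$ be a finite $2$-subgroup of $G$. To a $P$-invariant maximal torus $T'$, attach the $N$-class of the map $x\mapsto x^g$ from $P$ to $N$, where $T'^g=T$. Call two such tori \emph{linked} if these maps are linked. We must show that all $P$-invariant maximal tori are linked. Tori conjugate under $C_G(P)$ certainly are.

Let $H$ be a $P$-invariant subgroup which is the connected centraliser of a subgroup of a maximal torus. We show, by induction on $\rk H$, that the $P$-invariant maximal tori of $H$ are linked. The case $H=G$ is the one we want.

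Let $Z_H$ be the group of $2$-elements of $Z(H)$. It lies in every maximal torus of $H$, and $H=C_G^\circ(Z_H)$. We may assume that the maximal tori of $H$ are not central. Call $z\in H$ \emph{marked} if
\[z\notin Z_H,\qquad z^2\in Z_H,\qquad[z,P]\leq Z_H.\]
Every $P$-invariant maximal torus of $H$ contains a marked element.

For marked $z$, the group $C_H^\circ(z)=C_G^\circ(Z_H\gen z)$ is $P$-invariant and proper in $H$. Its maximal tori are those of $H$ which contain $z$. Some are $P$-invariant, by (b), and these are linked to one another by induction. Write $[z]$ for their class. It depends only on $zZ_H$. We must show that it does not depend on $z$ at all.

\begin{claim*}
If $z$ and $z'$ are marked and $[z,z']\in Z_H$, then $[z]=[z']$.
\end{claim*}

\begin{proofclaim}
Let $T_1$ be a $P$-invariant maximal torus of $C_H^\circ(z,z')$. Suppose first that $T_1\not\leq Z_H$. Then $H_1=C_H(T_1)=C_G^\circ(Z_HT_1)$ is proper in $H$ and contains $z$ and $z'$. Each of them lies in a $P$-invariant maximal torus of $H_1$, by (a) and (b). So $[z]=[z']$ by induction.

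We may therefore assume:
\begin{equation}\label{e:central}
\text{every torus of $H$ which centralises $z$ and $z'$ lies in $Z_H$.}
\end{equation}
The $2$-group $P'=\gen{P,z,z'}$ normalises a maximal torus of $C_H^\circ(z)$. Conjugating the whole situation, we may take this torus to be $T$. Let $W_H$ be the Weyl group of $H$ and $R$ its set of reflections, which is closed. Let $w\in W_H$ be the image of $z'$. Then $w^2=1$, and $w$ inverts $T/Z_H$ by \eqref{e:central}. So $w$ is central in $W_H$ by (c), and it inverts $T_s$ for every $s\in R$.

Suppose $\alpha_s(z)=1$ for some $s\in R$. Then $L_s\leq C_H^\circ(z)$. In a frame over $\gen{w,s}$ containing $z'$, write $z'=ak$ with $a\in Q_s$ and $k\in K_s$. This is $L_s$-conjugate to $\tau_sk$, which centralises $T_s$. So $z'$ centralises an $L_s$-conjugate of $T_s$, against \eqref{e:central}.

Hence $\alpha_t(z)=-1$ for all $t\in R$. For $s\in R$, the same is then true of the conjugate $z^s=zh_s$. So $\alpha_t(h_s)=1$ for all $s,t\in R$. This says that all Cartan numbers $\alpha_t\circ\alpha_s^\vee\in\bZ_2$ are even. For $s\neq t$, the product of the two Cartan numbers is the quantity $xy$ of \eqref{e:cartan}. It is divisible by $4$, hence zero. So the reflections in $R$ commute.

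By Proposition~\ref{p:odd} we have $w\in\gen R$, so $w=\prod_{s\in R}s$. Choose a frame $\Sigma\geq P'$ over the group generated by $R$ and the image of $P'$. Let $Z=\bigcap_R\ker\alpha_s\geq Z_H$. Since $T=Z\prod_RT_s$, there are $a_s\in Q_s\cap\Sigma$ with $z'\in Z\prod_Ra_s$.

The coset $z'Z$ determines each $a_sZ$, because a product of elements $t_s\in T_s$ lies in $Z$ only if every $t_s$ does. As $P$ fixes $z'Z$, we get $P\leq U$ for this Cayley datum. Let $g\in G_Z\leq H$ induce a Cayley automorphism. Then $z'^g\in T$. So $T^{g^{-1}}$ is a $P$-invariant maximal torus of $H$ which contains $z'$ and is linked to $T$.
\end{proofclaim}

Let $F=\{x\in H:[x,P]\leq Z(H)\}$ and $F_1=C_H(P)Z(H)$. Use bars for images modulo $Z(H)$. The marked elements are the $2$-elements of $F$ which map to involutions of $\overline F$. Taking commutators with $P$ embeds $F/F_1$ in the $2$-group $H^1(P,Z(H))$. So $\overline F=X\overline{F_1}$ for a Sylow $2$-subgroup $X$ of $\overline F$, by (F4).

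It follows that every involution of $\overline F$ is conjugate into $X$ under $C_H(P)$, and there it commutes with a fixed central involution of $X$. By the Claim, $[z]$ is constant.
\end{proof}

\subsection{Comparison with the algebraic group}\label{s:comparison}

\begin{proposition}\label{p:K}
The isomorphism of Proposition~\ref{p:tits} preserves the groups $K_s$.
\end{proposition}

\begin{proof}
If $h_s\neq1$, then $K_s(\Sigma)=C_\Sigma(D_s)$ and there is nothing to prove. Suppose $h_s=1$, so that $C_\Sigma(D_s)=\gen{\tau_s}\times K_s(\Sigma)$.

Let $E=C_{\cN_0}(D_s)$. For a $2$-element $x\in E$, put $\varepsilon(x)=1$ if $x\in K_s$, and $\varepsilon(x)=-1$ otherwise. This function is invariant under conjugation, multiplicative on $2$-subgroups, and trivial on $T_s^+$. By the focal subgroup theorem in the finite group $E/T_s^+$, it extends to a homomorphism $E\to\{\pm1\}$.

The pointwise stabiliser of $T_s$ in the Coxeter group $W_0$ is generated by the reflections $t\neq s$ which commute with $s$. For these, $Q_t\subseteq E$ by \eqref{e:comm}. So $E$ is generated by these $Q_t$ and by $E\cap T$, where $\varepsilon=\alpha_s$. It suffices to compute $\varepsilon(b)$ for $b\in Q_t$ from data preserved by the isomorphism.

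Let $A$ be the largest subtorus centralised by $s$ and $t$. The roots of $G_A$ form a system of type $A_1\times A_1$, $B_2$ or $G_2$. In the first case $\{s,t\}$ is closed, and $\varepsilon(b)=1$ by Proposition~\ref{p:two}.

In the other cases, use that $h_s=1$ means $\alpha_s^\vee\in2\Lambda$. All Cartan numbers $\alpha\circ\alpha_s^\vee$ are then even. This excludes $G_2$, and in $B_2$ it makes $s$ and $t$ the reflections in the short roots. Let $s',t'$ be the other two reflections. Their roots are those which vanish on $A\gen{\tau_s\tau_t}$, so $\{s',t'\}$ is closed.

Choose $a\in Q_s$, $a'\in Q_{s'}$ and $b'\in Q_{t'}$. The element $st=s't'$ inverts $T_sT_t$, and $T=AT_sT_t$. So $ab$ is $T$-conjugate to $a'b'u$ for some $u\in A$. By Proposition~\ref{p:two}, read in a frame of $G$, it is $G_A$-conjugate to $y=\tau_{s'}\tau_{t'}u$.

By the same proposition, $y$ is $W_A$-conjugate to $\tau_s\tau_t$ if $\varepsilon(b)=1$, and to $\tau_t$ otherwise. The group $W_A$ permutes $\{s,t\}$, since $h_{s'}$ and $h_{t'}$ are non-trivial. Hence $\varepsilon(b)=1$ if and only if neither $\alpha_s$ nor $\alpha_t$ vanishes at $y$. The element $y$ was computed from $\cN_0$ and the sets $Q$ alone, so the answer is the same for $G$ and $\bG$.
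\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:fusion}(ii)]
Identify $\cN_0$ with $\cN(\bG)$, and let $\varphi$ be the resulting isomorphism of Sylow $2$-subgroups. By Proposition~\ref{p:K}, $G$ and $\bG$ define the same Cayley moves on $\Hom(P,\cN_0)=\Hom(P,\cN)$.

By \eqref{e:rep} and Proposition~\ref{p:generation}, the quotient of this set by the moves and $\cN_0$-conjugacy is $\Hom(P,\bG)/\bG$. Its quotient by the moves and $\cN$-conjugacy is $\Hom(P,G)/G$. Conjugation by $\cN$ permutes the moves. So $\cN/\cN_0=W/W_0$ acts on the first quotient, and the second is the set of orbits.
\end{proof}

\subsection{Odd primes}\label{s:odd}

The next proposition varies the theme of \cite[\S~5]{BC}. The action of $\SL_2(\bF_p)$ in its proof is familiar from fusion systems at odd primes \cite{Oli}.

\begin{proposition}\label{p:real}
Let $p$ be an odd prime and $G$ a connected, $U_p^\perp$, ranked group. Let $\Theta$ be a maximal $p$-torus, with Weyl group $W(\Theta)$. Let $\pi\colon W(\Theta)\to X$ be a homomorphism whose image has order divisible by $p$.

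Then there is a $p$-element $w\in W(\Theta)$ such that $\pi(w)$ is non-trivial and conjugate to its inverse. If $p^2$ does not divide $|W(\Theta)|$, then $[\Theta,w]$ has Pr\"ufer rank $p-1$.
\end{proposition}

\begin{proof}
Argue by induction on $\rk G$, and view $\pi$ as defined on $N_G(\Theta)$. We may assume that $G$ is centreless. We may then assume that, for every $1\neq A\leq\Theta$, the image under $\pi$ of the Weyl group of $C_G^\circ(A)$ has order prime to $p$. In particular, $\pi$ kills every $p$-element which centralises a non-trivial subtorus of $\Theta$.

Take a $p$-element $n\in N_G(\Theta)$ with $\pi(n)\neq1$. Then $C_\Theta(n)$ is finite and non-trivial. Let $z$ be any element of order $p$ in it. Put $H=C_G^\circ(z)$ and $J=\pi(N_H(\Theta))$, a group of order prime to $p$.

We claim that $z$ and $n$ centralise no common non-trivial $p$-torus $\Theta_1$. Otherwise $n$ normalises a maximal $p$-torus of $C_H(\Theta_1)$, which some $c\in H$ conjugates to $\Theta$. Then $n^c$ normalises $\Theta$ and centralises $\Theta_1^c$, so $\pi(n^c)=1$. As $n^c\in nH$, we get $\pi(n)\in J$, which is absurd.

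The group $C_\Theta(n)$ normalises a maximal $p$-torus $\Theta'$ of $C_G^\circ(n)$, and $n\in\Theta'$. By the claim, $[\Theta',z]=\Theta'$. So some element of $\Theta'$ fixes $n$ and conjugates $z$ to $zn$. In particular $n$ has order $p$. Likewise some element of $\Theta$ fixes $z$ and conjugates $n$ to $nz$. These two elements induce $\SL_2(\bF_p)$ on $\gen{z,n}$. So some $x\in G$ inverts both $z$ and $n$.

By the Frattini argument, some $x_1\in xH$ normalises $\Theta$. Then $\pi(x_1)$ normalises $J$ and inverts $\pi(n)$ modulo $J$. By Sylow's theorem in $J\gen{\pi(n)}$, the element $\pi(n)$ is conjugate to its inverse. Let $w$ be the image of $n$ in $W(\Theta)$.

By the claim, $C_\Theta(n)$ acts faithfully on $\Theta'$. So if $p^2$ does not divide $|W(\Theta)|$, it has order $p$. Now $n$ makes the lattice of $\Theta$ a free $\bZ_p[\zeta_p]$-module, of rank $d$ say, and $|C_\Theta(n)|=p^d$. Hence $d=1$, and $\Theta=[\Theta,w]$ has rank $p-1$.
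\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:fusion}(iii)]
Suppose that $G$ is $U_p^\perp$ for an odd prime $p$. By (F1), some maximal $p$-torus $\Theta$ commutes with $T$. Let $\widetilde W=N_G(T\Theta)/C_G(T\Theta)$. By the Frattini argument it maps onto both $W$ and $W(\Theta)$. The kernel of the second map has order prime to $p$, because all $p$-elements of $C_G(\Theta)$ lie in $\Theta$. Therefore:
\begin{equation}\label{e:quot}
\text{$W(\Theta)$ maps onto a quotient of $W$ by a normal subgroup of order prime to $p$.}
\end{equation}

If $p$ divided $[W:W_0]$, then $W(\Theta)$ would have a quotient of odd order divisible by $p$. No non-trivial element of such a group is conjugate to its inverse, against Proposition~\ref{p:real}.

Now suppose $e>0$, and that $G$ is $U_p^\perp$ with $p=3$ or $p=7$. Fix an exotic factor of the root datum, and replace $G$ by the centraliser of the tori of all other factors. Then $W_0=G_{24}$, and $W$ acts faithfully on the exotic lattice $\bZ_2^3$. The kernel of reduction modulo $2$ is a $2$-group, so it lies in $W_0$. Since $W_0$ already maps onto $\GL_3(\bF_2)$, we get $W=G_{24}$. By \eqref{e:quot}, $W(\Theta)$ maps onto $\GL_3(\bF_2)$.

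Elements of order $7$ in $\GL_3(\bF_2)$ are not conjugate to their inverses. So Proposition~\ref{p:real} excludes $p=7$.

Let $p=3$. The kernel of $\widetilde W\to W$ is the Weyl group of $\Theta$ in the connected group $C_G(T)$. It has odd order by (a), hence order prime to $3$ by Proposition~\ref{p:real}. So $9$ does not divide $|W(\Theta)|$, and $[\Theta,w]$ has rank $2$ for every $w\in W(\Theta)$ of order $3$.

Two suitable elements of order $3$ in $\GL_3(\bF_2)$ generate a subgroup of order $21$. Lift them to $w,w'\in W(\Theta)$ of order $3$. Then $\gen{w,w'}$ has order divisible by $7$. By (c) it acts faithfully on $[\Theta,w][\Theta,w']$, which has rank at most $4$. But $\GL_4(\bZ_3)$ has no element of order $7$, since $3$ has order $6$ modulo $7$. This completes the proof of Theorem~\ref{t:fusion}.
\end{proof}

\subsection{Corollaries of Theorem~\ref{t:fusion}}

Here $G$ is a connected ranked group with no infinite elementary abelian subgroup.

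\begin{proof}[Proof of Corollary~\ref{c:fusion}]
By Theorem~\ref{t:fusion}(iii), $W=W_0$ and $e=0$. Apply Theorem~\ref{t:fusion}(ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:steinberg}]
By (F3) and Corollary~\ref{c:fusion}, we may assume $t\in T$. By the Frattini argument, $C_G(t)/C_G^\circ(t)\simeq C_W(t)/W_{\gen t}$. By Theorem~\ref{t:fusion}(iii) applied to $C_G^\circ(t)$, and Proposition~\ref{p:roots}(iv), the group $W_{\gen t}$ is generated by the reflections $s$ with $\alpha_s(t)=1$. So the quotient depends only on $t$ and the root datum.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:oneclass}]
A group with a definable strongly embedded subgroup has one class of involutions \cite[Theorem~10.19]{BN}. Suppose there is one class and $r\geq3$. Then the crystallographic group $W$ is transitive on the $2^r-1$ involutions of $T$. So $2^r-1$ divides $|W|$. Moreover every involution of $T$ lies in some $T_s$, so there are at least $2^r-1$ reflections.

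A crystallographic Coxeter group of rank at most $r$ has at most $2r^2$ reflections. Hence $r\leq6$. For $r=3$ and $r=5$, its order is not divisible by $7$ and $31$ respectively. For $r=4$, divisibility by $5$ forces type $A_4$, with only $10$ reflections. For $r=6$, divisibility by $7$ forces type $A_6$, with only $21$.
\end{proof}

\begin{center}
\rule{.7\textwidth}{.5pt}
\end{center}

\end{document}
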